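# A short proof of the Shen–Wu bound on Cheeger constants of random Belyi surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shen and Wu proved that a random Belyi surface has Cheeger constant less than $\frac3{2\pi}+\varepsilon$ with probability tending to one. We give a short, self-contained proof by cutting the surface along the zero set of a Gaussian function. The argument applies to every closed hyperbolic surface of large genus and gives the smaller constant $\frac1{2\sqrt2}$.

## 1. Introduction

Write $|A|$ for area and $\ell$ for length. The Cheeger constant of a closed, connected, oriented hyperbolic surface $X$ is

$$h(X)=\inf_A\frac{\ell(\partial A)}{\min(|A|,\,|X\setminus A|)},$$

where $A$ ranges over subsurfaces with smooth boundary and $0<|A|<|X|$. Requiring both sides to be connected gives the same number (Remark 1).

In the Brooks–Makover model [BM], one takes $2n$ oriented ideal triangles and pairs their $6n$ sides uniformly at random. Paired sides are glued midpoint to midpoint, respecting orientations. This gives a cusped surface $S_n^O$. Its conformal compactification $S_n^C$ is the *random Belyi surface*. It carries its own hyperbolic metric when it is connected and has genus at least $2$.

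### Previous results

Shen and Wu [SW, Theorem 1] proved that, for every $\varepsilon>0$,

$$\lim_{n\to\infty}\mathbb P\Big(h(S_n^C)<\frac3{2\pi}+\varepsilon\Big)=1. \tag{1}$$

They also remark, crediting a referee, that their method improves $\frac3{2\pi}\approx0.4775$ to $\frac3\pi\log\frac{1+\sqrt5}2\approx0.4595$.

For arbitrary closed surfaces of genus $g\to\infty$, Budzinski, Curien and Petri [BCP] proved $h\le\frac2\pi+o(1)$ using Poisson–Voronoi tessellations. Since $\frac2\pi\approx0.6366$, this does not imply (1). Shen and Wu ask whether $\frac2\pi$ can be replaced by $\frac12$. Earlier, Brooks and Żuk [BZ] obtained the asymptotic bound $0.4402$ for congruence covers of the modular surface.

To my knowledge, these are the best previous bounds, and [SW] contains the only previous proof of (1).

### What is new

**Theorem 1.** *For every closed hyperbolic surface $X$ of genus $g$ and every $R\ge6$,*

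$$\Big(1-\frac{e^R}{\sqrt{g-1}}\Big)\,h(X)\le\frac1{\sqrt2}\Big(\frac12+\frac2R\Big).$$

*In particular, taking $R=\frac14\log g$, we have $h(X)\le\frac1{2\sqrt2}+O(1/\log g)$ as $g\to\infty$, uniformly in $X$.*

**Theorem 2.** *There is an absolute constant $C$ such that, with probability $1-O(1/n)$,*

$$h(S_n^C)\le\frac1{2\sqrt2}+\frac C{\log n}.$$

Since $\frac1{2\sqrt2}\approx0.3536$, Theorem 2 implies (1), and Theorem 1 answers the question of Shen and Wu affirmatively.

The proof in [SW] uses Brooks's comparison of the cusped and compact metrics, the large cusps theorem, and a logarithmic bound on the number of cusps. It then subdivides the cusps, colours the pieces, and estimates a variance case by case. None of these steps is needed here. The only property of $S_n^C$ we use is that it is a connected surface of large genus.

We write $1=\sum u_j^2$, where the $u_j$ have supports of bounded diameter and $\sum|\nabla u_j|^2$ is at most about $\frac14$. We then take the sign of $f=\sum\xi_ju_j$, with independent Gaussian coefficients $\xi_j$. Distant values of $f$ are independent, so the cut is nearly balanced. At each point, $f$ and $\nabla f$ are independent, so the length of the cut is easy to estimate.

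### Sources of the ideas

Cutting by the sign of a Gaussian is the hyperplane rounding of Goemans and Williamson [GW]. Lyons [L] used it to bisect locally tree-like regular graphs, with the Gaussian waves of [CGHV]. See also Gaspers [G] for recent related work on sparse graphs.

Our length estimate is the first step of the classical Kac–Rice argument. Lemma 3 combines a standard test function for the bottom $\frac14$ of the spectrum of $\mathbb H$ (compare [C]) with the standard device of pushing a function down a covering by taking $L^2$ norms over preimages. Bounding length by a first moment and imbalance by a second moment is also the scheme of [BCP] and [SW]. No result from these papers is assumed below.

## 2. A partition of unity

Fix $X$ and $R\ge6$, and put $L=\frac12+\frac2R$.

**Lemma 3.** *There are finitely many Lipschitz functions $u_j:X\to[0,1]$ such that*

- **(a)** $\sum_j u_j^2=1$;
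- **(b)** $\sum_j|\nabla u_j|^2\le L^2$ *almost everywhere;*
- **(c)** $u_j(x)u_j(y)=0$ *whenever* $d(x,y)>2R+1$.

*Proof.* For a function $\psi$ on $[0,\infty)$, set

$$\|\psi\|^2=\int_{\mathbb H}\psi(d(x,z))^2\,dz=2\pi\int_0^\infty\psi(r)^2\sinh r\,dr,$$

which does not depend on $x\in\mathbb H$. Let $\eta(r)=e^{-r/2}\mathbf 1_{r<R}$ and $\varphi(r)=(R-r)\eta(r)$. Then $-\varphi'=\frac12\varphi+\eta$ for $r\ne R$. Also $\|\eta\|^2\le\pi R$, while

$$\|\varphi\|^2=\pi\int_0^R(R-r)^2(1-e^{-2r})\,dr\ge\pi\Big(\frac{R^3}3-\frac{R^2}2\Big)\ge\frac{\pi R^3}4 .$$

The triangle inequality gives $\|\varphi'\|\le L\|\varphi\|$. Multiply $\varphi$ by a positive constant so that $\|\varphi\|=1$.

Partition $X$ into finitely many Borel sets $P_j$ of diameter at most $1$. Their full preimages $Q_j$ under the covering $\mathbb H\to X$ partition $\mathbb H$. For $x\in\mathbb H$, define

$$u_j(x)=\Big(\int_{Q_j}\varphi(d(x,z))^2\,dz\Big)^{1/2}.$$

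This function is invariant under deck transformations, so it descends to $X$. Property (a) says that $\|\varphi\|=1$. Property (c) holds because $u_j$ vanishes outside the $R$-neighbourhood of $P_j$.

The function $\varphi^2$ is $C^1$ with compact support in $[0,\infty)$, and $|\nabla_xd(x,z)|=1$ for $x\ne z$. Hence $u_j^2$ is $C^1$ and can be differentiated under the integral sign. Where $u_j>0$, Cauchy–Schwarz gives

$$|\nabla u_j(x)|\le\frac1{u_j(x)}\int_{Q_j}|\varphi\varphi'|(d(x,z))\,dz\le\Big(\int_{Q_j}\varphi'(d(x,z))^2\,dz\Big)^{1/2}.$$

The right side is at most $L$, so the continuous function $u_j$ is Lipschitz, and therefore differentiable almost everywhere. A zero of $u_j$ is a minimum, so the gradient vanishes there if it exists. Squaring and summing over $j$ gives $\sum_j|\nabla u_j|^2\le\|\varphi'\|^2\le L^2$ almost everywhere. ∎

## 3. Proof of Theorem 1

Write $\langle F\rangle=|X|^{-1}\int_XF$ and $h=h(X)$. Every Lipschitz function $F:X\to[-1,1]$ satisfies

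$$h\cdot\big(\langle F^2\rangle-|\langle F\rangle|\big)\le\langle|\nabla F|\rangle. \tag{2}$$

Indeed, by mollification we may assume that $F$ is smooth. Let $m\in[-1,1]$ be a median of $F$. The coarea formula and Sard's theorem give

$$\int_X|\nabla F|=\int_{\mathbb R}\ell(\{F=t\})\,dt\ge h\int_{\mathbb R}\min\big(|\{F>t\}|,|\{F\le t\}|\big)\,dt=h\int_X|F-m|.$$

Since $|F-m|\ge F(F-m)$, inequality (2) follows.

Now let $\xi_j$ be independent standard Gaussian variables, let $\delta\in(0,1)$, and put

$$f=\sum_j\xi_ju_j,\qquad F=\max\big(-1,\min(1,f/\delta)\big).$$

Thus $F$ is a Lipschitz approximation to the sign of $f$. We estimate the expectations of the three terms in (2).

**Size.** By (a), each $f(x)$ is a standard Gaussian variable, so

$$\mathbb P(|f(x)|<\delta)\le\delta\sqrt{2/\pi}. \tag{3}$$

In particular, $\mathbb E\langle F^2\rangle\ge1-\delta$.

**Balance.** By symmetry, $\mathbb EF(x)=0$. If $d(x,y)>2R+1$, then by (c) the variables $F(x)$ and $F(y)$ depend on disjoint sets of the $\xi_j$, so $\mathbb E[F(x)F(y)]=0$. For all other pairs this expectation is at most $1$.

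A ball of radius $2R+1$ in $X$ has area at most $2\pi(\cosh(2R+1)-1)\le4\pi e^{2R}$, and $|X|=4\pi(g-1)$. Therefore

$$\big(\mathbb E|\langle F\rangle|\big)^2\le\mathbb E\big[\langle F\rangle^2\big]=\frac1{|X|^2}\iint\mathbb E[F(x)F(y)]\,dx\,dy\le\frac{e^{2R}}{g-1}.$$

**Length.** Fix a point $x$ at which all the $u_j$ are differentiable and (b) holds. Differentiating (a) gives

$$\mathbb E[f(x)\nabla f(x)]=\sum_ju_j(x)\nabla u_j(x)=0.$$

Since $f(x)$ and $\nabla f(x)$ are centred and jointly Gaussian, they are independent. By (3),

$$\mathbb E|\nabla F(x)|=\delta^{-1}\,\mathbb P(|f(x)|<\delta)\;\mathbb E|\nabla f(x)|\le\sqrt{2/\pi}\;\mathbb E|\nabla f(x)|. \tag{4}$$

By (b), $\mathbb E|\nabla f(x)|^2\le L^2$. The resulting bound $\mathbb E|\nabla f(x)|\le L$ already suffices for (1), as it leads to the constant $1/\sqrt{2\pi}<0.4$.

For the stated constant, use polar coordinates. A standard Gaussian vector in the plane is $\rho\theta$, where $\theta$ is a uniform unit vector independent of $\rho$, with $\mathbb E\rho=\sqrt{\pi/2}$ and $\mathbb E\rho^2=2$. The vector $\nabla f(x)$ has the law of $\rho M\theta$ for some linear map $M$. Hence $\mathbb E|M\theta|^2\le L^2/2$, and

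$$\mathbb E|\nabla f(x)|=\mathbb E\rho\cdot\mathbb E|M\theta|\le\sqrt{\pi/2}\cdot L/\sqrt2 .$$

Inserting this in (4) and integrating over $x$ gives $\mathbb E\langle|\nabla F|\rangle\le L/\sqrt2$.

Taking expectations in (2), we obtain

$$h\cdot\Big(1-\delta-\frac{e^R}{\sqrt{g-1}}\Big)\le\frac L{\sqrt2}.$$

Letting $\delta\to0$ proves Theorem 1. ∎

## 4. Proof of Theorem 2

Statement (1) now follows from the well-known fact that $S_n^C$ is connected with high probability and its genus tends to infinity in probability (see [BM]). For completeness, we prove a crude quantitative version. Together with Theorem 1, it gives Theorem 2.

**Lemma 4.** *With probability $1-O(1/n)$, the surface $S_n^C$ is connected and has genus at least $n/28$.*

*Proof.* Each component contains an even number $2k$ of triangles. A given set of $6k$ sides is paired within itself with probability $\binom{3n}{3k}/\binom{6n}{6k}$. Since $\binom{6n}{6k}\ge\binom nk\binom{2n}{2k}\binom{3n}{3k}$, the surface is disconnected with probability at most

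$$\sum_{k=1}^{n-1}\frac{\binom{2n}{2k}\binom{3n}{3k}}{\binom{6n}{6k}}\le\sum_{k=1}^{n-1}\binom nk^{-1}=O(1/n).$$

Call a cusp *short* if at most six of the $6n$ triangle corners meet there. Starting at a given corner, walk around its cusp, revealing each gluing as it is crossed. If the cusp is short, one of the first six crossings leads into a triangle already visited. Up to and including the first such crossing, the partner of the side being crossed is uniform among at least $6n-11$ sides, of which at most $18$ belong to visited triangles.

A given corner therefore lies at a short cusp with probability at most $108/(6n-11)$, so the expected number of short cusps is $O(1)$. By Markov's inequality, there are at most $n/14$ of them with probability $1-O(1/n)$.

There are at most $6n/7$ other cusps. On this event the total number $N$ of cusps is thus at most $13n/14$. If the surface is also connected, Euler's formula $2-2g=N-3n+2n$ gives $g\ge n/28$. ∎

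## 5. Two remarks

**Remark 1 (connected sides).** Let $h'$ be the infimum defining $h$, restricted to cuts with both sides connected. We recall why $h'=h$. Put $\mu(A)=\min(|A|,|X\setminus A|)$. It suffices to show $\ell(\partial A)\ge h'\mu(A)$, which we do by induction on the number of curves in $\partial A$.

If there are none, then $\mu(A)=0$. Otherwise, choose a minimal subfamily of these curves that disconnects $X$. By minimality, it is the common boundary of a connected set $B$ and its connected complement. The remaining curves bound the symmetric difference $A\triangle B$, up to a null set. Since $\mu$ is subadditive under symmetric difference,

$$\ell(\partial A)\ge h'\mu(B)+h'\mu(A\triangle B)\ge h'\mu(A).$$

**Remark 2 (cusps).** Theorem 1 also holds for connected complete hyperbolic surfaces of finite area, with $|X|/4\pi$ in place of $g-1$. In Lemma 3, take the partition locally finite. All sums over $j$ are then locally finite, and $F$ is locally Lipschitz.

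Inequality (2) holds as before for compactly supported functions. Apply it to $\chi_kF$, where $\chi_k$ decreases linearly from $1$ to $0$ between depths $k$ and $k+1$ in each cusp. Since $\chi_k\to1$ and $\int|\nabla\chi_k|\to0$, inequality (2) holds for $F$. The rest of the proof is unchanged.

In particular, $h(S_n^O)\le\frac1{2\sqrt2}+O(1/\log n)$ for *every* connected gluing. This recovers and strengthens the corollary on $S_n^O$ in [SW].
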